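\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{{\rm Cov}}

\title[Singular sets in optimal transportation]{Sharp dimension bounds for singular sets in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the optimal transportation map between two measurable densities in $\R^n$ which are bounded away from zero and infinity. If the target has $C^k$ boundary, we prove that the singular set has local upper Minkowski dimension at most $n-1+\frac{1}{k+1}$, and we show that this number is optimal for all $k\ge1$, $n\ge2$. For smooth targets we get the conjectured bound $n-1$, which was known for the Hausdorff dimension and smooth densities. The proof starts from the Blaschke--Santal\'o functional evaluated on the multiples of a transportation potential.
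\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the Brenier solution to the Monge--Amp\`ere equation
\begin{equation}\label{MA}
g(\nabla u)\det D^2u=f .
\end{equation}
Here $f,g$ are measurable probability densities on bounded open sets $\Omega,\Omega'\subset\R^n$, $n\ge2$, and for some $\lambda>0$
\begin{equation}\label{dens}
\lambda\le f\le\lambda^{-1}\ \text{ on }\Omega,\qquad \lambda\le g\le\lambda^{-1}\ \text{ on }\Omega'.
\end{equation}
By Brenier's theorem \cite{Br}, there are convex Lipschitz functions on $\R^n$,
$$
u(x)=\max_{y\in{\rm conv}\,\overline{\Omega'}}\bigl(\la x,y\ra-v(y)\bigr),\qquad
v(y)=\max_{x\in{\rm conv}\,\overline{\Omega}}\bigl(\la x,y\ra-u(x)\bigr),
$$
such that $\nabla u$ pushes $f\,dx$ forward onto $g\,dy$ and $\nabla v$ pushes $g\,dy$ forward onto $f\,dx$. The {\bf singular set} is
$$
\Sigma=\{x\in\Omega:\ \partial u(x)\cap\partial\Omega'\ne\emptyset\}.
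$$
It is relatively closed. On $\Omega\setminus\Sigma$ the optimal map $\nabla u$ is a locally H\"older homeomorphism onto an open set, and it is smooth there if $f,g$ are smooth (see Proposition \ref{regular}).

We write $|A|$ for the volume of $A$ and $A_r$ for its open $r$-neighborhood. The upper Minkowski dimension $\overline{\dim}_MA$ of a bounded set is the infimum of those $s$ for which $|A_r|=O(r^{n-s})$ as $r\to0$. It dominates the Hausdorff dimension.

It has long been conjectured that the singular set has dimension at most $n-1$ (see the introduction of Kitagawa--McCann \cite{KM}). For smooth data this was proved recently.

\begin{theorem}[Chen, Li, Li, Liu, Wu \cite{CLLLW}]\label{known}
Let $\Omega,\Omega'$ be bounded smooth domains and let $f,g$ be smooth and satisfy \eqref{dens}. Then the optimal map is smooth outside a relatively closed set of Hausdorff dimension at most $n-1$.
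\end{theorem}

Partial regularity itself requires nothing beyond \eqref{dens}. This leads to the following question: {\it how large can the singular set be when the densities are merely measurable, and how does the answer depend on the smoothness of the target?}

We first recall some earlier work.

\begin{itemize}
\item Partial regularity.

Caffarelli \cite{Ca} proved regularity for convex targets and showed that without convexity the map can be discontinuous. Figalli \cite{Fi} described the singular set in the plane. Figalli and Kim \cite{FK} proved in all dimensions, under \eqref{dens}, that it is a closed null set. De Philippis and Figalli \cite{DF} treated general costs, and Goldman and Otto \cite{GO} found a variational proof for H\"older densities.

\item Special targets.

Finer structure is known for targets made of several convex pieces (Kitagawa--McCann \cite{KM}, Chen--Liu \cite{CL}) and for polygons (Chen--Li--Liu \cite{CLL}). See also McCann--Rakshit \cite{MR} on discontinuities for nonconvex domains.

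\item Alexandrov subsolutions.

Mooney \cite{Mo} proved that a convex function with $\det D^2u\ge1$ is strictly convex outside an $\mathcal H^{n-1}$-null set. His theorem concerns a different exceptional set. We follow him in using only a one-sided bound on the determinant, together with coverings by sections.

\item The Blaschke--Santal\'o functional and transportation.

Kolesnikov \cite{Ko} evaluates Blaschke--Santal\'o-type functionals on Kantorovich potentials $\Phi$ and studies them along the family of measures $e^{-t\Phi}dx$, $t>0$. Combining the variances of this family with integration by parts in $\int\la x,\nabla\Phi\ra e^{-\Phi}dx$, he proves that the maximizers are homogeneous.
\end{itemize}

By a {\bf $C^k$ graph} we mean the graph, in some orthonormal coordinates, of a $C^k$ function on $\R^{n-1}$. The boundary of a bounded $C^k$ domain is contained in finitely many $C^k$ graphs, and the boundary of a polyhedron in finitely many $C^\infty$ graphs. Our main result is the following.

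\begin{theorem}\label{main}
Assume \eqref{dens}, and let $\partial\Omega'$ be contained in finitely many $C^k$ graphs, $k\ge1$. Then for every compact $F\subset\Omega$ and every $\varepsilon>0$ there is $C$ such that
$$
|(\Sigma\cap F)_r|\le C\,r^{\frac{k}{k+1}-\varepsilon},\qquad 0<r<1.
$$
Thus $\overline{\dim}_M(\Sigma\cap F)\le n-1+\frac1{k+1}$. If the graphs are $C^\infty$, then $\overline{\dim}_M(\Sigma\cap F)\le n-1$, and $\Sigma$ has Hausdorff dimension at most $n-1$.
\end{theorem}

This contains Theorem \ref{known}. It removes all smoothness assumptions on $f$, $g$ and $\Omega$, and it bounds the volume of a neighborhood of $\Sigma$. The dependence on $k$ is optimal.

\begin{theorem}\label{sharp}
For all $n\ge2$, $k\ge1$, $\varepsilon>0$ there exist $\Omega,\Omega',f,g$ satisfying \eqref{dens} with some $\lambda>0$, and a compact $F\subset\Omega$, such that $\Omega'$ has $C^k$ boundary and the discontinuity points of $\nabla u$ in $F$ form a set of upper Minkowski dimension greater than $n-1+\frac1{k+1}-\varepsilon$.
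\end{theorem}

Our first lemma resembles the method of \cite{Ko}, applied to a potential which need not be a maximizer. Homogeneity is then lost, but the covariance ellipsoids of the measures $e^{-t\Phi}dx$ can still be compared at different values of $t$, and the Blaschke--Santal\'o inequality bounds their volume. This is done in section 2. We cover $\Sigma$ by these ellipsoids. In section 3 we count the ellipsoids attached to a semialgebraic set. In section 4 we bound their total surface area by induction on $t$, in the manner of Yomdin's volume growth theorem \cite{Yo}, and prove Theorem \ref{main}. Theorem \ref{sharp} is proved in section 5.

\section{The Blaschke--Santal\'o functional of a transportation potential}

{\bf Assumption on the potential:} $u$ is a convex Lipschitz function on $\R^n$, $B$ is a closed ball, and
\begin{equation}\label{push}
|\{x\in B:\nabla u(x)\in A\}|\le\Lambda|A|\quad\text{for all Borel sets }A.
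\end{equation}
The Brenier potential satisfies \eqref{push} with $\Lambda=\lambda^{-2}$ on every $B\subset\Omega$.

In this section $c,C$ are positive constants depending only on $n$ and $\Lambda$, except in Proposition \ref{regular}. We write $\asymp$ for two-sided bounds with such constants. For $y\in\R^n$ and $t>0$ put
$$
\Phi_y(x)=u(x)-\la x,y\ra-\min_B\bigl(u-\la\cdot,y\ra\bigr),\qquad S_{y,t}=\{x\in B:t\Phi_y(x)\le1\},
$$
$$
Z_{y,t}=\int_Be^{-t\Phi_y}dx,\qquad \mu_{y,t}=\frac{e^{-t\Phi_y}1_B\,dx}{Z_{y,t}},\qquad
v_t(y)=\frac1t\log\int_Be^{t(\la x,y\ra-u(x))}dx.
$$
The function $v_t$ is smooth and convex. Its gradient $\nabla v_t(y)\in B$ is the barycenter of $\mu_{y,t}$, and $D^2v_t(y)=t\,\Cov_{y,t}$, where $\Cov_{y,t}$ is the covariance matrix of $\mu_{y,t}$.

\begin{lemma}\label{BS}
One has $|S_{y,t}|\le eZ_{y,t}\le e\sqrt\Lambda\,(2\pi e/t)^{n/2}$.
\end{lemma}

\begin{proof}
The first inequality is clear. Put $\Psi(x)=t\Phi_y(x+\nabla v_t(y))$ on $B'=B-\nabla v_t(y)$, put $\Psi=+\infty$ elsewhere, and write $Z=Z_{y,t}$. Since $e^{-\Psi}$ has barycenter $0$, the functional Blaschke--Santal\'o inequality \cite{AKM} gives $Z\int e^{-\Psi^*}\le(2\pi)^n$, where $\Psi^*$ is the Legendre transform. Since $0\in B'$, integration by parts gives
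$$
\int_{B'}\la x,\nabla\Psi\ra e^{-\Psi}dx=nZ-\int_{\partial B'}\la x,\nu\ra e^{-\Psi}d\mathcal H^{n-1}\le nZ.
$$
By \eqref{push}, the inequality $\Psi\ge0$, and Jensen's inequality,
$$
\Lambda t^{-n}\int e^{-\Psi^*}\ge\int_{B'}e^{-\Psi^*(\nabla\Psi)}dx=\int_{B'}e^{\Psi-\la x,\nabla\Psi\ra}dx
\ge\int_{B'}e^{-\la x,\nabla\Psi\ra}e^{-\Psi}dx\ge e^{-n}Z .
$$
Multiplying by $Z$ completes the proof.
\end{proof}

Up to the constant, this volume bound for sections is classical (see \cite{Mo}).

We use the norms
$$
\|\xi\|_{y,t}^2=Kt^2\la\Cov_{y,t}\xi,\xi\ra=Kt\la D^2v_t(y)\xi,\xi\ra,
$$
where the absolute constant $K$ is fixed in the next lemma. Their balls are smooth versions of Macbeath regions \cite{ELR}, and item (1) below is the self-concordance of the logarithmic Laplace transform \cite{BE}.

\begin{lemma}\label{norms}
For $K$ large enough the following holds. Let $\|y'-y\|_{y,t}\le100$ and $t'\ge t$. Then
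\begin{enumerate}
\item $\frac12\|\cdot\|_{y,t}\le\|\cdot\|_{y',t}\le2\|\cdot\|_{y,t}$;
\item $c\|\cdot\|_{y,t}\le\|\cdot\|_{y',t'}\le C\frac{t'}t\|\cdot\|_{y,t}$;
\item the point $\nabla v_{t'}(y')$ and all $x\in B$ with $y'\in\partial u(x)$ belong to the ellipsoid
$$
E(y,t)=\{x:\ t|\la x-\nabla v_t(y),\xi\ra|\le C\|\xi\|_{y,t}\ \text{ for all }\xi\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $\|\xi\|^2_{y,t}$ with respect to $y$ in a direction $\eta$ is $Kt^3$ times a third central moment of $\mu_{y,t}$. Moments of linear functions under a log-concave measure are comparable, so this derivative is at most an absolute constant times $K^{-1/2}\|\xi\|^2_{y,t}\|\eta\|_{y,t}$ in absolute value. Integrating along $[y,y']$, first with $\xi=\eta=y'-y$ and then with any $\xi$, we get (1).

Let $x_0\in B$ be any zero of $\Phi_y$. By convexity,
\begin{equation}\label{dilate}
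S_{y,t'}\subset S_{y,t}\subset x_0+\tfrac{t'}t(S_{y,t'}-x_0),\qquad t'\ge t>0.
\end{equation}
Let $w$ be the oscillation of $\la\cdot,\xi\ra$ on $S_{y,t}$. The layer-cake formula and \eqref{dilate} give $Z_{y,t}\asymp|S_{y,t}|$ and $\int\la x-x_0,\xi\ra^2d\mu_{y,t}\le Cw^2$. Also, $\mu_{y,t}$ dominates $c$ times the uniform probability measure on the convex body $S_{y,t}$, so the variance of $\la\cdot,\xi\ra$ is at least $cw^2$. Hence
\begin{equation}\label{width}
\|\xi\|_{y,t}\asymp tw,\qquad |\la\nabla v_t(y)-x_0,\xi\ra|\le Cw .
\end{equation}
Together with \eqref{dilate} this proves (2) and (3) for $y'=y$. The general case follows from (1), because integration of $D^2v_t$ along $[y,y']$ gives $t|\la\nabla v_t(y')-\nabla v_t(y),\xi\ra|\le C\|\xi\|_{y,t}$.
\end{proof}

Let $a_1\le\dots\le a_n$ be the square roots of the eigenvalues of $\Cov_{y,t}$. They are proportional to the semi-axes of $E(y,t)$. Put
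$$
b(y,t)=\max\{|\xi|:\|\xi\|_{y,t}\le1\}=\frac1{\sqrt K\,ta_1},\qquad p(y,t)=a_2\cdots a_n .
$$
Thus $p$ is comparable to the surface area of $E$. By \eqref{width}, $a_1\cdots a_n\asymp|S_{y,t}-S_{y,t}|\asymp|S_{y,t}|$. So Lemma \ref{BS} yields
\begin{equation}\label{det}
a_1\le Ct^{-1/2},\qquad p(y,t)\le C\,t^{1-\frac n2}\,b(y,t).
\end{equation}

\begin{definition}
A set $\mathcal N$ is {\bf $t$-separated} if $\|y'-y\|_{y,t}\ge1$ for all distinct $y,y'\in\mathcal N$. The {\bf cell} of $y$ is $Q(y,t)=\{z:\|z-y\|_{y,t}\le2\}$.
\end{definition}

The following facts are consequences of Lemma \ref{norms} and the usual volume comparison.
\begin{itemize}
\item[(S1)] The cells of a maximal $t$-separated subset of a set cover that set.
\item[(S2)] If $\mathcal N$ is $t$-separated, the balls $\{z:\|z-y\|_{y,t}<\frac15\}$, $y\in\mathcal N$, are disjoint, and the cells overlap at most $C$ times. If one point is chosen in each cell, the chosen points, counted with multiplicity, split into at most $C$ sets which are $t$-separated.
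\item[(S3)] For $L\ge1$, an $Lt$-separated subset of $Q(y,t)$ has at most $CL^n$ points.
\item[(S4)] If $\|y'-y\|_{y,t}\ge\frac1{20}$, then $t\la\nabla v_t(y')-\nabla v_t(y),y'-y\ra\ge c$.
\end{itemize}
For the last claim in (S2), note that each chosen point is within distance $1$ of at most $C$ others, and color greedily. For (S4), integrate $D^2v_t$ over $[y,y']\cap Q(y,t)$.

We end the section by justifying the definition of $\Sigma$. The statement is essentially due to Figalli and Kim \cite{FK}; we include a proof based on Lemma \ref{BS}.

\begin{proposition}\label{regular}
Let $u$ be the Brenier potential and assume \eqref{dens}. Then $\Omega\setminus\Sigma$ is open, $u$ is differentiable there, and $\nabla u$ maps it homeomorphically onto an open subset of $\Omega'$.
\end{proposition}

\begin{proof}
Let $x_0\in\Omega$ and suppose that $\partial u(x_0)$ meets $\Omega'$. We claim that it is a single point. If not, choose $y_0\in\Omega'$ in its relative interior, and normalize so that $x_0=y_0=0$ and $u\ge u(0)=0$. Constants below do not depend on the small parameter $h$.

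The set $S=\{x\in{\rm conv}\,\overline\Omega:u\le h\}$ contains the ball of radius $ch$ about $0$. So $\theta hS^\circ\subset\Omega'$ for a small fixed $\theta\in(0,1)$, where $S^\circ$ is the polar set. If $y\in\theta hS^\circ$ and $x\in{\rm conv}\,\overline\Omega\setminus S$, then $hx/u(x)\in S$, whence $\la x,y\ra<u(x)$. Therefore $\partial v(y)\subset S$. By \eqref{dens}, $|S|\ge ch^n|S^\circ|$. Since $|S||S^\circ|\ge c$, we get $|S|\ge ch^{n/2}$.

Choose a unit vector $e$ in the span of $\partial u(0)$, and let $y^*$ maximize $\la\cdot,e\ra$ on $\partial u(0)$. Since $0$ is in the relative interior of $\partial u(0)$, we have $|\la x,e\ra|+|\la x,y^*\ra|\le Ch$ on $S$. In particular, the projection of $S$ onto $e^\perp$ has measure at least $ch^{n/2-1}$. The function $\tilde u=u-\la\cdot,y^*\ra$ is nonnegative, it is at most $Ch$ on $S$, and $\tilde u(se)=o(s)$ as $s\downarrow0$. Fix a ball $B\subset\Omega$ centered at $0$. The convex set $B\cap\{\tilde u\le Ch\}$ contains a fixed multiple of $S$ and a segment parallel to $e$ of length $R(h)h$, where $R(h)\to\infty$ as $h\to0$. Its volume is thus at least $cR(h)h^{n/2}$. This contradicts Lemma \ref{BS} and proves the claim.

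The same claim holds for $v$. By upper semicontinuity of subdifferentials, the sets $\{x\in\Omega:\partial u(x)\cap\Omega'\neq\emptyset\}$ and $\{y\in\Omega':\partial v(y)\cap\Omega\ne\emptyset\}$ are open, and $\nabla u,\nabla v$ are mutually inverse continuous maps between them. Finally, $\partial u(x)$ meets $\overline{\Omega'}$ for every $x\in\Omega$, so the first set is $\Omega\setminus\Sigma$.
\end{proof}

Hence $u$ is a strictly convex Alexandrov solution of \eqref{MA} on $\Omega\setminus\Sigma$. By Caffarelli's interior theory (see \cite{FiBook}) it is locally $C^{1,\alpha}$ there, and smooth if $f,g$ are smooth.

\section{Counting the cells}

The {\bf complexity} of a semialgebraic set is a bound on the number and the degrees of the polynomials defining it; the coefficients are not restricted. By the Tarski--Seidenberg theorem, sets defined by first-order formulas of bounded size have bounded complexity. We need the following result (see \cite{Yo}, \cite{Gr}, \cite{BN}).

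\begin{theorem}[Yomdin, Gromov]\label{YG}
A compact semialgebraic subset of $[-2,2]^n$ of dimension at most $d$ and complexity at most $D$ is the union of at most $C(n,D)$ images of $C^2$ maps $(0,1)^d\to\R^n$ whose first and second derivatives are bounded by $1$. For $d=0$ the images are points.
\end{theorem}

The next lemma is a form of Dudley's argument \cite{Du}.

\begin{lemma}\label{dudley}
Let $\varphi$ be a $C^2$ map from a cube in $\R^d$ to $\R^n$ with bounded first and second derivatives. Let $w$ be a smooth convex function with $\nabla w$ bounded on the image of $\varphi$. There is $C$, depending only on these bounds and on $d,n$, such that $G(z)=w(\varphi(z))+C|z|^2$ satisfies $D^2G\ge D\varphi^T(D^2w+I)D\varphi$ and, with $y=\varphi(z)$, $y'=\varphi(z')$,
$$
|\nabla G(z)-\nabla G(z')|\ge\max\Bigl(|z-z'|,\ \la\nabla w(y)-\nabla w(y'),y-y'\ra^{1/2}\Bigr).
$$
\end{lemma}

\begin{proof}
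The first inequality is the chain rule. Both $D\varphi(z)(z-z')$ and $D\varphi(z')(z-z')$ equal $y-y'+O(|z-z'|^2)$. Hence, for large $C$,
$$
\la\nabla G(z)-\nabla G(z'),z-z'\ra\ge\la\nabla w(y)-\nabla w(y'),y-y'\ra+|z-z'|^2,
$$
and the second inequality follows.
\end{proof}

{\bf Assumption on the hypersurface:} $0<\delta<1$, and $V$ is the graph of a $C^2$ function over a cube in $\R^{n-1}$ which is a union of closed cubes of the grid $\delta\mathbb Z^{n-1}$. On each of these cubes the function is a polynomial of degree at most $D$. The parts of $V$ over the small cubes are denoted by $V_j$.

From now until the end of section 4, constants may also depend on $B$, the Lipschitz constant of $u$, the degree $D$, and bounds on $\max_V|y|$ and on the $C^2$ norm of the function. They do not depend on $t\ge1$, on $\delta$, or on the parameter $L\ge2$. Constants which may depend on $L$ are written $C_L$.

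For $y\in V$ the density of $\mu_{y,1}$ is bounded below on $B$. So Lemma \ref{norms}(2) gives
\begin{equation}\label{bbound}
b(y,t)\le C,\qquad y\in V,\ t\ge1.
\end{equation}
Let $\sigma_t$ be the Riemannian volume on $V$ induced by the norms $\|\cdot\|_{y,t}$. Define the tangential version of $b$:
$$
\ell(y,t)=\max\{|\xi|:\ \xi\in T_yV,\ \|\xi\|_{y,t}\le1\}.
$$

\begin{lemma}\label{global}
\begin{enumerate}
\item $\int_V\ell(y,t)\,d\sigma_t\le Ct^{\frac n2-1}$ for all $t\ge1$.
\item If every $\mathcal N_j\subset V_j$ is $\delta^{-2}$-separated, then $\sum_j\#\mathcal N_j\le C\delta^{1-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{dudley} to $w=v_t$ and the graph parametrization of $V$. The map $\nabla G$ is injective and bounded, so $\int\det D^2G\,dz\le C$. Let $\alpha_1\le\dots\le\alpha_{n-1}$ be the eigenvalues of the form $D^2v_t(y)$ on $T_yV$. Then $\ell=(Kt\alpha_1)^{-1/2}$, and
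$$
(Kt)^{1-\frac n2}\ell\,d\sigma_t=(\alpha_2\cdots\alpha_{n-1})^{1/2}d\mathcal H^{n-1}\le\prod_i(1+\alpha_i)\,d\mathcal H^{n-1}\le\det D^2G\,dz .
$$
This proves (1).

For (2) take $t=\delta^{-2}$. Split the small cubes into $2^{n-1}$ classes, so that distinct cubes of one class are at distance at least $\delta$. By (S4) and Lemma \ref{dudley}, the values of $\nabla G$ at all the points belonging to one class are $c\delta$-separated. They lie in a bounded subset of $\R^{n-1}$, so their number is at most $C\delta^{1-n}$.
\end{proof}

A part of $V$ of small area is counted as if it had dimension $n-2$.

\begin{lemma}\label{small}
Let $A\subset V_j\cap Q(y_0,t)$ be semialgebraic and let $\mathcal N\subset A$ be $Lt$-separated. Then
$$
\#\mathcal N\le CL^{\frac n2-1}+C_L\,\sigma_t(A),
$$
where the constants also depend on the complexity of $A$.
\end{lemma}

\begin{proof}
Work in coordinates centered at $y_0$ and orthonormal for $\|\cdot\|_{y_0,t}$. In these coordinates $\sigma_t\asymp\mathcal H^{n-1}$ on $A$. Put $\eta=c_0/L$ with a small constant $c_0$. By (S3) it suffices to show that $\#\mathcal N\le CL^{n/2-1}$ when $\mathcal H^{n-1}(A)$ is less than a small multiple of $\eta^{n-1}$.

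Let $\widehat V\supset V_j$ be the entire polynomial graph and $\nu$ its unit normal. The sets $A_i=A\cap\{|\nu_i|\ge n^{-1/2}\}$ cover $A$. Let $A'$ be the union of their boundaries relative to $\widehat V$. It is a compact semialgebraic subset of $Q(y_0,t)$, of bounded complexity and of dimension at most $n-2$.

Every $y\in A_i$ is within distance $\eta$ of $A'$. Otherwise every path in $\widehat V$ of length at most $\eta$ starting at $y$ stays in $A_i$. Consider the projection along the $i$-th axis. Every segment of length at most $\eta/\sqrt n$ starting at the projection of $y$ then lifts to $A_i$. Hence $\mathcal H^{n-1}(A)\ge c\eta^{n-1}$, which we have excluded.

Move each point of $\mathcal N$ to a nearest point of $A'$. If $c_0$ is small, Lemma \ref{norms} and (S2) show that the new points are at mutual distances at least $\frac1{20}$ in their norms at time $Lt$. Put
$$
w=t\bigl(v_{Lt}-\la\nabla v_t(y_0),\cdot\ra\bigr).
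$$
In our coordinates $|\nabla w|\le C$ on $Q(y_0,t)$, by Lemma \ref{norms}(3). By (S4), $\la\nabla w(y)-\nabla w(y'),y-y'\ra\ge c/L$ for any two new points. Cover $A'$ by the maps of Theorem \ref{YG} and apply Lemma \ref{dudley} to each of them. The new points in one image give a $cL^{-1/2}$-separated subset of a bounded set in $\R^{n-2}$. Such a subset has at most $CL^{(n-2)/2}$ points.
\end{proof}

\section{Size of the singular set}

Consider the sums
$$
P(t)=\sum_j\sup_{\mathcal N}\sum_{y\in\mathcal N}p(y,t),\qquad
U(t)=t^{1-\frac n2}\sum_j\sup_{\mathcal N}\sum_{y\in\mathcal N}\ell(y,t),
$$
where the $j$-th supremum is over the $t$-separated subsets of $V_j$. We want to bound $P$. The auxiliary sum $U$ controls the cells in which $P$ can grow.

\begin{proposition}\label{step}
For all $t\ge1$ and $L\ge2$,
$$
U(Lt)\le C\,U(t)+C_L,\qquad P(Lt)\le C\,P(t)+C_L\,U(t).
$$
\end{proposition}

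\begin{proof}
Fix $j$, an $Lt$-separated set $\mathcal N'\subset V_j$, and a maximal $t$-separated set $\mathcal N\subset V_j$. By (S1) the cells of $\mathcal N$ cover $\mathcal N'$. Fix $y_0\in\mathcal N$ and write $Q=Q(y_0,t)$. For $y\in V_j\cap Q$ put
$$
\ell_0(y)=\max\{|\xi|:\xi\in T_yV,\ \|\xi\|_{y_0,t}\le1\},\qquad \ell^*=\max_{V_j\cap Q}\ell_0 .
$$
By Lemma \ref{norms}, $\ell_0(y)\asymp\ell(y,t)$ and $\ell(y,Lt)\le C\ell_0(y)$. By (S2),
\begin{equation}\label{lstar}
t^{1-\frac n2}\sum_j\sum_{y_0\in\mathcal N}\ell^*\le C\,U(t).
\end{equation}

The sets $\{y\in V_j\cap Q:2^{-i-1}\ell^*<\ell_0(y)\le2^{-i}\ell^*\}$, $i\ge0$, are semialgebraic of bounded complexity. Applying Lemma \ref{small} to each of them and summing over $i$, we get
$$
\sum_{y\in\mathcal N'\cap Q}\ell(y,Lt)\le CL^{\frac n2-1}\ell^*+C_L\int_{V_j\cap Q}\ell(y,t)\,d\sigma_t .
$$
Multiply by $(Lt)^{1-n/2}$ and sum over $y_0$ and $j$. The first inequality follows from \eqref{lstar}, (S2) and Lemma \ref{global}(1).

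In view of \eqref{lstar}, the second inequality follows from
\begin{equation}\label{local}
\sum_{y\in\mathcal N'\cap Q}p(y,Lt)\le C\,p(y_0,t)+C_L\,t^{1-\frac n2}\ell^*.
\end{equation}
Write $a_i,b,p$ for the values at $(y_0,t)$, and let $e_1,\dots,e_n$ be the corresponding orthonormal eigenbasis of $\Cov_{y_0,t}$. Put $\eta=c_0L^{-n}$ with a small constant $c_0$.

{\bf Case 1: $\ell^*\ge\eta b$.} By \eqref{det} and Lemma \ref{norms}(2), each term on the left of \eqref{local} is at most $Ct^{1-n/2}b$. By (S3) there are at most $CL^n$ terms, and \eqref{local} follows.

{\bf Case 2: $\ell^*<\eta b$.} Every tangent hyperplane meets ${\rm span}(e_1,e_2)$ nontrivially. Hence $\ell^*\ge(\sqrt Kta_2)^{-1}$, and so
\begin{equation}\label{gap}
a_1<\eta a_2 .
\end{equation}
The function $\la y,e_1\ra/b$ is the first coordinate in an orthonormal system for $\|\cdot\|_{y_0,t}$. Its derivative along any tangent vector of $V_j\cap Q$ of unit length in this norm is at most $\ell^*/b<\eta$. Apply Theorem \ref{YG} to $V_j\cap Q$ in these coordinates. On the image of each map, the first coordinate oscillates by at most $C\eta$. Thus $V_j\cap Q$ lies within $\|\cdot\|_{y_0,t}$-distance $C\eta$ of at most $C$ hyperplanes parallel to $e_1^\perp$.

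Let $d_i(y)$ be the square root of the determinant of the form $\Cov_{y,Lt}$ on $e_i^\perp$. The sum $\sum d_i^2$ is the $(n-1)$-th elementary symmetric function of the eigenvalues, so $p(y,Lt)\le\sum_id_i(y)$. On $Q$ we have $\Cov_{y,Lt}\le C\,\Cov_{y_0,t}$, by Lemma \ref{norms}(2). By \eqref{gap}, $d_i(y)\le Cpa_1/a_i\le C\eta p$ for $i\ge2$. By (S3), these terms contribute at most $Cp$ to \eqref{local}.

It remains to sum $d_1(y)$ over the points of $\mathcal N'\cap Q$ lying near one of the hyperplanes, say $\Pi$. Put
$$
\Pi_y=\{z\in\Pi:\|z-y\|_{y,Lt}<c_1\},
$$
where the constant $c_1\le\frac15$ is so small that $\Pi_y\subset\{z:\|z-y_0\|_{y_0,t}\le100\}$. These sets are disjoint by (S2). The $\|\cdot\|_{y,Lt}$-distance from $y$ to $\Pi$ is at most $CL\eta$, which is less than $c_1/2$ if $c_0$ is small. Hence
$$
\mathcal H^{n-1}(\Pi_y)\asymp\frac{1}{(Lt)^{n-1}d_1(y)},\qquad
\det D^2(v_{Lt}|_\Pi)\asymp(Lt)^{n-1}d_1(y)^2\ \text{ on }\Pi_y .
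$$
The gradient of $v_{Lt}|_\Pi$ is injective. By Lemma \ref{norms}(3), it maps $\bigcup\Pi_y$ into the projection of $E(y_0,t)$ onto $e_1^\perp$. Consequently
$$
\sum_yd_1(y)\le C\int_{\bigcup\Pi_y}\det D^2(v_{Lt}|_\Pi)\,d\mathcal H^{n-1}\le Ca_2\cdots a_n=Cp .
$$
This proves \eqref{local}.
\end{proof}

For $M\subset\R^n$ write $X(M)=\{x\in B:\partial u(x)\cap M\ne\emptyset\}$.

\begin{proposition}\label{spline}
For every $\varepsilon>0$, all sufficiently small $\delta$ and $0<r\le\delta^3$,
$$
|X(V)_r|\le C_\varepsilon\,r^{1-\varepsilon}\delta^{-1}.
$$
\end{proposition}

\begin{proof}
Put $t_i=\delta^{-2}L^i$. By \eqref{det}, \eqref{bbound} and Lemma \ref{global}(2),
$$
P(t_0)+U(t_0)\le C\delta^{n-2}\delta^{1-n}=C\delta^{-1}.
$$
Let $C_0\ge2$ be the constant $C$ of Proposition \ref{step}. By induction, $U(t_i)\le C_LC_0^i\delta^{-1}$ and $P(t_i)\le C_L(i+1)C_0^i\delta^{-1}$. Since $C_0$ does not depend on $L$, we can fix $L$ with $L^{\varepsilon/2}\ge2C_0$. Then
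$$
P(t_i)\le C_\varepsilon t_i^{\varepsilon/2}\delta^{-1}.
$$

Let $y\in V$. By \eqref{bbound}, $a_1(y,t_0)\ge c\delta^2\ge r$. By \eqref{det} there is a last $t_i$ with $a_1(y,t_i)\ge r$. Call it $t(y)$. Then $t(y)\le Cr^{-2}$, and Lemma \ref{norms}(2) gives $a_1(y,t(y))\le CLr$. Therefore the $r$-neighborhood of $E(y,t(y))$ has volume at most $C_Lr\,p(y,t(y))$.

For all $i,j$ choose a maximal $t_i$-separated subset of $\{y\in V_j:t(y)=t_i\}$. By (S1) and Lemma \ref{norms}(3), the corresponding ellipsoids cover $X(V)$. Hence
$$
|X(V)_r|\le C_Lr\sum_{t_i\le Cr^{-2}}P(t_i)\le C_\varepsilon r^{1-\varepsilon}\delta^{-1}. \qedhere
$$
\end{proof}

\begin{theorem}\label{sard}
Let $u$ satisfy \eqref{push} and let $M$ be a $C^k$ graph, $k\ge1$. Then for every $\varepsilon>0$ there is $C$ such that $|X(M)_r|\le Cr^{\frac k{k+1}-\varepsilon}$ for $0<r<1$.
\end{theorem}

\begin{proof}
We may assume that $r$ is small. Since $|B_r\setminus B|\le Cr$, we only consider points $x\in B\cap X(M)_r$. Since $\partial u(B)$ is bounded, only a bounded part of $M$ matters.

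Let $k=1$. For convex $u$, the diameter of the image under $\partial u$ of the ball of radius $r$ about $x$ is at most $Cr^{1-n}\Delta u(\{x\}_{4r})$. The integral of this bound over $B$ is at most $Cr$. So the diameter exceeds $\sqrt r$ only on a set of volume at most $C\sqrt r$. At almost all the remaining points $\nabla u(x)$ is within distance $\sqrt r$ of $M$, and by \eqref{push} these points also have volume at most $C\sqrt r$.

Let $k\ge2$, let $M$ be the graph of $\gamma$, and put $\delta=r^{1/(k+1)}$. Let $\{\psi_j\}$ be the partition of unity formed by products of cubic B-splines on the grid $\delta\mathbb Z^{n-1}$. Let $\gamma_j$ be the Taylor polynomial of $\gamma$ of degree $k$ at the $j$-th node, and put $\tilde\gamma=\sum\psi_j\gamma_j$. This is a $C^2$ function, and it is a polynomial of bounded degree on each grid cube. On bounded sets
$$
|D^i(\tilde\gamma-\gamma)|\le C_1\delta^{k-i},\qquad i=0,1,2.
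$$
Let $V^\pm$ be the graphs of $\tilde\gamma\pm2C_1\delta^k$ over a cube containing the projection of $\partial u(B)$ in its interior. They satisfy the assumption of section 3 with uniform constants.

Join $x$ to a point of $X(M)$ by a segment of length less than $r$. The image of this segment under $\partial u$ is connected and meets $M$. So it either lies in the layer between $V^-$ and $V^+$, or meets $V^-\cup V^+$. By \eqref{push} and Proposition \ref{spline},
$$
|B\cap X(M)_r|\le C\delta^k+|X(V^-)_r|+|X(V^+)_r|\le C\delta^k+C_\varepsilon r^{1-\varepsilon}\delta^{-1}\le C_\varepsilon' r^{\frac k{k+1}-\varepsilon}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $F$ by finitely many balls $B\subset\Omega$ and $\partial\Omega'$ by finitely many $C^k$ graphs $M$. The sets $X(M)$ cover $\Sigma\cap F$, so Theorem \ref{sard} gives the estimate. For $C^\infty$ graphs let $k\to\infty$. The Hausdorff bound follows by exhausting $\Omega$ with compact sets.
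\end{proof}

\section{Main example}

In this section we prove Theorem \ref{sharp}. We start from a planar potential with very eccentric sections, of the kind introduced by Wang \cite{Wa}. In a sequence of these sections we open many parallel cracks. The eccentricity makes the resulting teeth on the boundary of the target small in $C^k$.

Fix an even integer $m>2k$. All constants may depend on $m$.

{\bf Step 1: a homogeneous potential.} On $\R^2$ put
$$
R=(x_1^2+x_2^{2m})^{\frac1{2m}},\qquad H=R^{m+1}+\theta x_2^2R^{m-1}.
$$
Then $H(s^mx_1,sx_2)=s^{m+1}H(x)$. The Hessian of $R^{m+1}=|(x_1,x_2^m)|^{1+1/m}$ is positive definite for $x_2\ne0$. For $x_2=0$, $x_1\neq0$, it degenerates only in the direction $e_2$, and in this direction the second term has positive second derivative. By compactness of $\{R=1\}$ and scaling, for a small fixed $\theta>0$,
$$
D^2H\asymp{\rm diag}(R^{1-m},R^{m-1})\quad\text{on }\R^2\setminus\{0\}.
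$$
So $H$ is $C^1$, strictly convex and superlinear, and $\det D^2H\asymp1$.

Choose $\theta'>0$ with $\theta'H\le\frac18$ on the unit disc. Inside the disc let $W$ be a regularized maximum of $\theta'H+\frac18$ and $\frac12|x|^2$, and outside let $W=\frac12|x|^2$. Then $W$ is convex, even in each variable, smooth away from $0$, and equal to $\theta'H+\frac18$ near $0$. With $\bar R=\min(R,1)$,
\begin{equation}\label{W}
D^2W\asymp{\rm diag}(\bar R^{1-m},\bar R^{m-1}).
\end{equation}

{\bf Step 2: one crack.} Let $0<\rho<\frac1{10}$; constants will not depend on $\rho$. With $\psi=W-\frac12|x|^2$ put
$$
q(x)=\tfrac12|x|^2+\rho^2\sum_{i=-1}^1\psi\Bigl(\frac{x-ie_2}\rho\Bigr),\qquad \beta(\tau)=\partial_2q(0,\tau).
$$
On $[0,1]$ the function $\beta$ increases from $0$ to $1$, and $\beta(1-\tau)=1-\beta(\tau)$. The profile of a tooth will be $\Theta(s)=(1-s^m)_+^m\in C^{m-1}(\R)$. Define $h\colon[0,1]\to[0,\rho]$ by $\Theta(h/\rho)=\beta$, that is,
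$$
h=\rho\,(1-\beta^{1/m})^{1/m}.
$$
Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $0<\tau<1$ put
$$
\tilde h(\tau)=h(\tau)-\rho\chi(4\tau),\qquad l(\tau)=\Bigl(\frac1\tau+\frac1{1-\tau}+\frac1\rho\Bigr)^{-1},\qquad \omega=\rho^{1-m}l^m .
$$
We claim that
\begin{equation}\label{hb}
|\tilde h^{(i)}|\le Cl^{1-i},\qquad|\omega^{(i)}|\le C\omega l^{-i},\qquad i=0,1,2.
\end{equation}
The second bound is direct. For the first, note that $\zeta(s)=(\partial_2W(0,s))^{1/m}$ is smooth on $[0,\infty)$, linear near $0$, and equal to $s^{1/m}$ for $s\ge1$. For $\tau\le\frac12$, the function $z=\beta^{1/m}=\rho^{1/m}\zeta(\tau/\rho)$ therefore satisfies $z\le Cl/\rho$, $|z'|\le C/\rho$ and $|z''|\le C/\rho^2$. On this interval $h/\rho$ is a smooth function of $z$, equal to $1$ at $z=0$. For $\tau\ge\frac12$ the same bounds hold for $z=(1-\beta)^{1/m}$, and $h/\rho$ is a smooth function of this $z$, vanishing at $z=0$. This proves \eqref{hb}.

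Define
$$
J(x)=\rho|x_1|\,\chi(4x_2)\,\chi\Bigl(\frac{x_1}\rho\Bigr)+|x_1|\,\tilde h(|x_2|)\,\chi\Bigl(\frac{x_1}{\omega(|x_2|)}\Bigr),
$$
where the second term is zero unless $0<|x_2|<1$. The function $J$ is Lipschitz, and smooth for $x_1\ne0$. We estimate its Hessian there.

The Hessian of the first term is bounded, and it vanishes in the three discs of radius $\rho$ outside which $D^2q=I$. By \eqref{hb}, the entries $\partial_{11},\partial_{12},\partial_{22}$ for the second term are $O(l/\omega)$, $O(1)$, $O(\omega/l)$. On the support of this term $|x_1|\le2\omega$, so \eqref{W} gives $D^2q\asymp{\rm diag}(l/\omega,\omega/l)$. Hence, for a small fixed $\kappa>0$,
$$
\tfrac12D^2q\le D^2(q+\kappa J)\le2D^2q\qquad\text{for }x_1\ne0 .
$$
Across the {\bf crack} $\{0\}\times[-1,1]$, the derivative $\partial_1(q+\kappa J)$ jumps by $2\kappa h(|x_2|)\ge0$. It follows that $q+\kappa J$ is strictly convex. Off the crack it is smooth, with Hessian determinant $\asymp1$. Its subdifferential at $(0,\tau)$, $0\le\tau\le1$, is $[-\kappa h(\tau),\kappa h(\tau)]\times\{\beta(\tau)\}$. So the image of the crack is the tooth
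\begin{equation}\label{tooth}
\bigl\{|y_1|\le\kappa\rho,\ |y_2|\le\Theta\bigl(y_1/(\kappa\rho)\bigr)\bigr\}.
\end{equation}

{\bf Step 3: many cracks.} The function $q+\kappa J-\frac12|x|^2$ is supported in $[-2\rho,2\rho]\times[-2,2]$. For $N\ge3$ take $\rho=\frac1{5N}$, and add to $\frac12|x|^2$ the translates of this function by $\frac iNe_1$, $1\le i\le N$. We get a convex function $q_N$ with $N$ cracks, equal to $\frac12|x|^2$ outside $[-2,2]^2$.

Fix a small disc $\mathcal D$ about $(1,0)$. Using a cutoff, modify $H$ on a compact subset of $\mathcal D$, so that it stays even in $x_2$ with positive definite Hessian and equals its second-order Taylor polynomial near $(1,0)$. The quadratic part of this polynomial is diagonal. After a fixed translation and diagonal rescaling, we can therefore replace it there by $q_N$. Call the result $H_N$.

For all large $j$ put
$$
s_j=2^{-j},\qquad N_j=\bigl\lfloor s_j^{2-m/k}\bigr\rfloor,\qquad \mathcal D_j=\{(s_j^mx_1,s_jx_2):x\in\mathcal D\}.
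$$
The sets $\mathcal D_j$ are disjoint. Define $\tilde u(x)=s_j^{m+1}H_{N_j}(x_1/s_j^m,x_2/s_j)$ on $\mathcal D_j$, and $\tilde u=H$ elsewhere. This function is continuous and locally convex away from $0$, hence convex. It is strictly convex, superlinear, even in $x_2$, and differentiable at $0$. Away from the cracks and the origin it is smooth, with $\det D^2\tilde u\asymp1$.

Thus $\nabla\tilde u$ is a diffeomorphism from the open upper half-plane minus the cracks onto the open upper half-plane minus the teeth. By \eqref{tooth} the latter set is $\{y_2>\gamma(y_1)\}$, where $\gamma$ is a sum of rescaled copies of $\Theta$ with disjoint supports. The copies coming from $\mathcal D_j$ are located at $y_1\asymp s_j$, and have height $\asymp s_j^m$ and width $\asymp s_j/N_j$. Their derivatives of order at most $k$ are bounded by
$$
Cs_j^m(N_j/s_j)^k\le Cs_j^k\to0 .
$$
Hence $\gamma\in C^k(\R)$.

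{\bf Step 4: the transportation problem.} On $\R^n$ put
$$
u(x)=\tilde u(x_1,x_2)+|x_2|+\tfrac12(x_3^2+\dots+x_n^2).
$$
Then $\nabla u$ is a diffeomorphism from the complement of a closed null set onto $\mathcal U=\{|y_2|>1+\gamma(y_1)\}$, with Jacobian $\asymp1$. Choose a bounded open set $\Omega'\subset\mathcal U$ with $C^k$ boundary which coincides with $\mathcal U$ near $\pm e_2$. Its preimage is bounded and open, and contains almost all of a small open ball about $0$. Let $\Omega$ be the union of the preimage and this ball. Let $f$ be constant on $\Omega$, and define $g$ by \eqref{MA}. Then \eqref{dens} holds, and $\nabla u$ is the optimal map by the uniqueness in Brenier's theorem.

Let $F\subset\Omega$ be a closed ball about $0$. The $N_j$ cracks in $\mathcal D_j$ have length $\asymp s_j$ and spacing
$$
r_j\asymp s_j^m/N_j\asymp s_j^{m+\frac mk-2}.
$$
The map $\nabla u$ is discontinuous on their products with $\R^{n-2}$, endpoints excepted. So, for large $j$, the $r_j$-neighborhood of the discontinuity points in $F$ has volume at least $cN_jr_js_j\asymp s_j^{m+1}$. These points therefore form a set of upper Minkowski dimension at least
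$$
n-\frac{m+1}{m+\frac mk-2}.
$$
This number tends to $n-1+\frac1{k+1}$ as $m\to\infty$, which proves Theorem \ref{sharp}. \qed

\begin{remark}
The singular set in this example is a countable union of pieces of hyperplanes, and $g$ is not continuous up to the boundary. So we do not determine the best Hausdorff dimension for finite $k$, or the best Minkowski dimension for densities smooth up to the boundary. Nor do we address the stronger conjecture that $\Sigma$ has the same structure as the non-differentiability set of a convex function (see \cite{Go}).
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKM} S.~Artstein-Avidan, B.~Klartag, V.~Milman, The Santal\'o point of a function, and a functional form of the Santal\'o inequality, Mathematika 51 (2004).

\bibitem{BN} G.~Binyamini, D.~Novikov, The Yomdin--Gromov algebraic lemma revisited, Arnold Math. J. 7 (2021).

\bibitem{Br} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991).

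\bibitem{BE} S.~Bubeck, R.~Eldan, The entropic barrier: exponential families, log-concave geometry, and self-concordance, Math. Oper. Res. 44 (2019).

\bibitem{Ca} L.~Caffarelli, The regularity of mappings with a convex potential, J. Amer. Math. Soc. 5 (1992).

\bibitem{CLLLW} S.~Chen, Q.-R.~Li, Y.~Li, J.~Liu, X.~Wu, Hausdorff dimension of the singular set in optimal transport, arXiv:2610.28228.

\bibitem{CLL} S.~Chen, Y.~Li, J.~Liu, Optimal (partial) transport to non-convex polygonal domains, arXiv:2311.15655.

\bibitem{CL} S.~Chen, J.~Liu, Regularity of singular set in optimal transportation, arXiv:2210.13841.

\bibitem{DF} G.~De Philippis, A.~Figalli, Partial regularity for optimal transport maps, Publ. Math. IH\'ES 121 (2015).

\bibitem{Du} R.~M.~Dudley, Metric entropy of some classes of sets with differentiable boundaries, J. Approx. Theory 10 (1974).

\bibitem{ELR} G.~Ewald, D.~G.~Larman, C.~A.~Rogers, The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space, Mathematika 17 (1970).

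\bibitem{Fi} A.~Figalli, Regularity properties of optimal maps between nonconvex domains in the plane, Comm. Partial Differential Equations 35 (2010).

\bibitem{FiBook} A.~Figalli, The Monge--Amp\`ere equation and its applications, EMS, 2017.

\bibitem{FK} A.~Figalli, Y.-H.~Kim, Partial regularity of Brenier solutions of the Monge--Amp\`ere equation, Discrete Contin. Dyn. Syst. 28 (2010).

\bibitem{Go} M.~Goldman, A variational approach to regularity theory in optimal transportation, arXiv:1907.05627.

\bibitem{GO} M.~Goldman, F.~Otto, A variational proof of partial regularity for optimal transportation maps, arXiv:1704.05339.

\bibitem{Gr} M.~Gromov, Entropy, homology and semialgebraic geometry, Ast\'erisque 145--146 (1987).

\bibitem{KM} J.~Kitagawa, R.~McCann, Free discontinuities in optimal transport, arXiv:1708.04152.

\bibitem{Ko} A.~V.~Kolesnikov, Homogeneous maximizers of the Blaschke--Santal\'o-type functionals, arXiv:2602.09818.

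\bibitem{MR} R.~McCann, A.~Rakshit, Discontinuities in optimal transport between nonconvex domains, arXiv:2611.03950.

\bibitem{Mo} C.~Mooney, Partial regularity for singular solutions to the Monge--Amp\`ere equation, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Wa} X.-J.~Wang, Some counterexamples to the regularity of Monge--Amp\`ere equations, Proc. Amer. Math. Soc. 123 (1995).

\bibitem{Yo} Y.~Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
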